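\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\les{\lesssim}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\S{\mathbb{S}}
\renewcommand\H{\mathbb{H}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\cK{\mathcal{K}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cC{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Radial Schr\"odinger maps into generic K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial Schr\"odinger maps from $\R^{2+1}$ into a compact K\"ahler manifold. For a generic metric in any K\"ahler class we show that they are global and scatter, with no restriction on the energy or on the curvature.
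\end{abstract}

\maketitle

\section{Introduction}

Let $(N,J,g)$ be a compact K\"ahler manifold of complex dimension $d\ge1$. The subject of this article is the Schr\"odinger map equation for $u:\R^{2+1}\to N$,
\begin{equation}\label{SM}
u_t=J\tau(u),\qquad u(0)=u_0,
\end{equation}
where $\tau(u)=\nabla_1\partial_1u+\nabla_2\partial_2u$ is the tension field. The flow conserves
\[
E(u)=\frac12\int_{\R^2}|\nabla u|^2dx .
\]
Both the equation and the energy are unchanged by $u(t,x)\to u(\lambda^2t,\lambda x)$, so the problem is {\em energy critical}.

Embed $N$ in a Euclidean space, and for $y\in N$ let $H^\infty_y$ be the set of maps with $u-y\in H^s$ for all $s$. The local theory is as follows.

\begin{theo}[Ding--Wang \cite{DW}, McGahagan \cite{Mc}]\label{local}
For $u_0\in H^\infty_y$ the problem \eqref{SM} has a unique solution in $C([-T,T];H^\infty_y)$, where $T>0$ depends only on the target and on $\|\nabla u_0\|_{H^3}$.
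\end{theo}

Small energy solutions are global. This was shown by Chang, Shatah and Uhlenbeck \cite{CSU} for radial and equivariant maps into surfaces. Without symmetry it is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1} for $N=\S^2$ and to Li \cite{Li} for compact K\"ahler targets; see also \cite{DM}.

For large data, the wave map theory \cite{ST} suggests that harmonic maps are the only obstruction to global existence and scattering. This is the threshold conjecture, see \cite{Ta}. Harmonic maps can indeed concentrate in finite time \cite{MRR,Pe}. Without symmetry the regularity part of the conjecture is open, while its scattering part fails on $\S^2$ because of travelling waves \cite{Co,We}. With symmetry, Gustafson and Koo \cite{GK} proved global existence for radial maps into $\S^2$. Bejenaru, Ionescu, Kenig and Tataru proved scattering for equivariant maps into $\S^2$ with energy below $4\pi$ in \cite{BIKT2}, and into $\H^2$ with any energy in \cite{BIKT3}. These large data results rest on virial identities, whose sign comes from the constant curvature of the target. No signed identity of this kind is known for a general target, even when $N$ is a surface.

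Here we treat general targets in the class of {\em radial} maps $u=u(t,r)$. A radial harmonic map with finite energy is constant, so the conjectured threshold in this class is infinite. We prove that this prediction is correct for generic metrics. Fix a compact complex manifold $(N,J)$ and a K\"ahler class on it. Let $\cK$ be the set of K\"ahler metrics in this class, with the $C^\infty$ topology. It is an open subset of an affine Fr\'echet space, hence a Baire space.

\begin{theo}\label{MT}
For every $E<\infty$ there is an open and dense set $\cK_E\subset\cK$ such that the following holds for $g\in\cK_E$.

i) If $u_0\in H^\infty_y$ is radial and $E(u_0)\le E$, then the solution of \eqref{SM} is global and
\begin{equation}\label{L4}
\int_\R\int_{\R^2}|\nabla u|^4dxdt\le C(g,E).
\end{equation}
Moreover $\partial_ru$, written in a Coulomb frame, scatters as $t\to\pm\infty$.

ii) Every radial map $u_0$ with $E(u_0)\le E$ is the initial value of a global finite energy solution which is a limit of smooth solutions, satisfies \eqref{L4} and scatters.

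In particular, for $g$ in a dense $G_\delta$ subset of $\cK$ these conclusions hold at all energies.
\end{theo}

The frame is introduced in Section \ref{gauge}. The notion of solution in ii) and the meaning of scattering are given in Section \ref{cauchy}. For $d=1$ the theorem applies to a generic metric in each conformal class on a closed surface of any genus, which is the setting of \cite{CSU}.

The theorem has limits. It does not identify the exceptional metrics, so it does not decide the question for a metric given in advance. It says nothing about maps without symmetry, and we do not claim uniqueness in ii).

The proof begins with the concentration compactness method of Kenig and Merle \cite{KM}, which was used for Schr\"odinger maps in \cite{BIKT2}. We arrange it so that no stability theory is needed. The rigidity step is new and uses no monotonicity formula. It has two parts.

First, for every metric, a critical element obeys bounds of the form $|\partial_t^ju|\les\la r\ra^{-2j}$ whose constants involve only $j+10$ derivatives of $g$. The equation alone would suggest about $2j$ derivatives. The gain is possible because a critical element does not radiate.

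Second, for a generic metric only constant solutions obey such bounds. To see this we add to the K\"ahler potential a bump of width $\mu^{-1}$ and height $\mu^{-k}$. A solution which crosses the bump emits a wave of time frequency $\mu$ and amplitude about $\mu^{-k}$. The bounds of the first step allow only $\mu^{-1.1k+C}$ for this wave at distance $\mu^{1/10}$ from the origin.

The first part uses the splitting into incoming and outgoing waves, which goes back to Enss \cite{En} and was applied to nonlinear problems by Tao \cite{Tao} and by Killip, Tao and Visan \cite{KTV}. The central role of solutions without radiation is familiar from the work of Duyckaerts, Kenig and Merle \cite{DKM}. The principle that generic perturbations make bound states radiate appears, for perturbations of periodic solutions, in Sigal \cite{Si} and in Soffer and Weinstein \cite{SW}. In our setting the solution is large and need not be periodic, and nothing is known about the spectrum of its linearization.

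\subsection{Definitions and notations}
Radial functions are identified with functions of $r$, and their Lebesgue spaces refer to $rdr$ unless stated otherwise. We set $\Delta_1=\partial_r^2+\frac1r\partial_r-\frac1{r^2}$. To $\psi:(0,\infty)\to\C^d$ we associate the function $\Psi=e^{i\theta}\psi$ on $\R^2$, so that $\Delta\Psi=e^{i\theta}\Delta_1\psi$ and
\begin{equation}\label{emb}
\|\psi\|_{L^\infty}+\|\psi/r\|_{L^2}+\|\partial_r\psi\|_{L^2}\les\|\nabla\Psi\|_{L^2}.
\end{equation}
Minkowski's inequality gives
\begin{equation}\label{hardy}
\Big\|\int_r^\infty f\,\frac{ds}s\Big\|_{L^2}\les\|f\|_{L^2},\qquad
\Big\|\int_r^\infty f\,ds\Big\|_{L^2}\les\|f\|_{L^1}.
\end{equation}
We fix a finite atlas and an embedding of $N$, both independent of $g$, and put $[g]_k=\|g\|_{C^k}+\|g^{-1}\|_{C^0}$. The adjoint of a vector or matrix is denoted by $*$.

\section{The equation in the Coulomb gauge}\label{gauge}

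This section recalls the generalized Hasimoto transform of \cite{CSU}. For K\"ahler targets in one space dimension see \cite{RRS}.

\subsection{Frames}
A frame at $y\in N$ is a complex linear isomorphism $e:\C^d\to T_yN$. We embed the bundle of frames in a Euclidean space. The $g$-unitary frames form a compact submanifold $\mathcal F_g$. For $a\in\C^d$ let $H_e(a)$ be the horizontal lift of $ea$ to $e$.

Since $g$ is K\"ahler, its curvature has the form
\[
e^{-1}R(ea,eb)e=\cR_e(ab^*-ba^*),\qquad e\in\mathcal F_g .
\]
Here $\cR_e$ is a complex linear map on $d\times d$ matrices which preserves Hermitian matrices and depends smoothly on $e$. We write $\cR'_e(a)$ for its derivative along $H_e(a)$.

\subsection{The evolution of the differentiated field}
Let $u$ be a radial solution in $H^\infty_y$. The Coulomb condition on a radial unitary frame $e$ along $u$ is $\nabla_re=0$. Write
\[
u_r=e\psi,\qquad u_t=e\psi_0,\qquad \nabla_te=ieV,
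\]
with $V$ Hermitian. After a time dependent unitary change of frame we have $V(t,\infty)=0$. The equation \eqref{SM} says that $\psi_0=i(\partial_r+\frac1r)\psi$. Thus
\begin{equation}\label{frame}
\partial_re=H_e(\psi),\qquad \partial_te=H_e\big(i(\partial_r+\tfrac1r)\psi\big)+ieV .
\end{equation}
The curvature identity $i\partial_rV=\cR_e(\psi\psi_0^*-\psi_0\psi^*)$ becomes
\begin{equation}\label{dV}
\partial_rV=-\cR_e\big((\partial_r+\tfrac2r)(\psi\psi^*)\big).
\end{equation}
Integrating by parts from infinity we find
\begin{equation}\label{V}
V=-\cR_e(\psi\psi^*)+\int_r^\infty\Big(\frac2s\cR_e-\cR_e'(\psi)\Big)(\psi\psi^*)\,ds .
\end{equation}
Finally $\nabla_tu_r=\nabla_ru_t$ gives
\begin{equation}\label{psi}
(i\partial_t+\Delta_1)\psi=V\psi .
\end{equation}
When the curvature is not parallel the equation \eqref{psi} is not closed, so we keep $e$ as an unknown. The system is invariant under time translations and under
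\[
(e,\psi)(t,r)\to\big(e(\lambda^2t,\lambda r),\lambda\psi(\lambda^2t,\lambda r)\big).
\]

\section{The Cauchy problem}\label{cauchy}

\subsection{Linear estimates}
If $(i\partial_t+\Delta_1)\psi=F$ on an interval containing $t_0$, then
\begin{equation}\label{str}
\|\psi\|_{L^\infty L^2\cap L^4L^4}+\|\psi/r\|_{L^2L^2}+\|r^{\frac12}\psi\|_{L^4L^\infty}
\les\|\psi(t_0)\|_{L^2}+\|F\|_{L^{4/3}L^{4/3}}.
\end{equation}
The right side also controls $\Psi$ in $L^2H^{1/2}_{loc}$. For the first norm this is the Strichartz estimate for $\Psi$. For the others it suffices to take $F=0$, by the Christ--Kiselev lemma \cite{CK}. The local smoothing bound is in \cite{CS}. The bound for $\psi/r$ is the Kato--Yajima estimate \cite{KY} for $\psi/r$, which is a radial free wave on $\R^4$. The last bound follows by the $TT^*$ argument, because the kernel of $r^{1/2}e^{it\Delta_1}r^{1/2}$ is bounded by a multiple of
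\[
(rr')^{\frac12}|t|^{-1}|J_1(rr'/2t)|\les|t|^{-\frac12}.
\]

\subsection{Gauged solutions}
A {\em gauged solution} on an interval $I$ is a pair
\[
e\in C(I\times(0,\infty);\mathcal F_g),\qquad \psi\in C(I;L^2)\cap L^4_{loc}(I;L^4),
\]
which solves \eqref{frame} in the sense of distributions and \eqref{psi} in Duhamel form, with $V$ given by \eqref{V}. The term $H_e(i\partial_r\psi)$ is defined by the product rule, as $e(t)\in H^1_{loc}$. The associated map $u$ is the base point of $e$. We set
\[
M(\psi)=\|\psi(t)\|_{L^2}^2=\frac{E(u)}\pi,\qquad S_I(\psi)=\|\psi\|_{L^4(I;L^4)}^4 ,
\]
and call $M$ the mass. We say that $\psi$ {\em scatters} as $t\to\pm\infty$ if $e^{-it\Delta_1}\psi(t)$ converges in $L^2$.

By \eqref{hardy} and $\|\psi\|_{L^6L^3}^3\le\|\psi\|_{L^\infty L^2}\|\psi\|^2_{L^4L^4}$ we have
\begin{equation}\label{nl}
\|V\|_{L^2L^2}\les(1+\|\psi\|_{L^\infty L^2})\|\psi\|_{L^4L^4}^2 .
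\end{equation}
Hence $V\psi\in L^{4/3}L^{4/3}$ locally in time. Since $V$ is Hermitian, the mass is conserved. By \eqref{str} and a continuity argument,
\begin{equation}\label{small}
S_I(\psi)\les M(\psi)^2\quad\text{if $M(\psi)$ is small.}
\end{equation}
If $I$ is unbounded and $S_I(\psi)<\infty$, then \eqref{str} and \eqref{nl} show that $\psi$ scatters at each infinite end of $I$.

We never need uniqueness for gauged solutions. The next lemma is used in its place.

\begin{lema}\label{weak}
Let $g_n\to g$ in $\cK$. Let $(e_n,\psi_n)$ be gauged solutions for $g_n$ on compact intervals $I_n$, with $M(\psi_n)$ and $S_{I_n}(\psi_n)$ bounded. Assume that $I_n$ converges to a nondegenerate closed interval $I$, possibly unbounded. Then along a subsequence there is a gauged solution $(e,\psi)$ for $g$ on $I$ such that $e_n\to e$ locally uniformly, and $\psi_n(t_n)\rightharpoonup\psi(t)$ in $L^2$ whenever $t_n\in I_n$ and $t_n\to t\in\R$.
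\end{lema}

\begin{proof}
The functions $V_n\psi_n$ are bounded in $L^{4/3}L^{4/3}$. So $\psi_n$ is weakly equicontinuous in time and bounded in $L^2H^{1/2}_{loc}$. A subsequence therefore converges weakly at each time, and strongly in $L^p_{loc}(I\times(0,\infty))$ for $p<4$. By \eqref{frame}, $e_n$ is locally bounded in $L^\infty H^1$ and $\partial_te_n$ in $L^2H^{-1}$. Hence $e_n$ is locally equicontinuous.

The part $s>R$ of the integral in \eqref{V} has size
\[
O\big(R^{-2}+R^{-1}\|\psi_n(t)\|_{L^3}^3\big).
\]
Thus $V_n\to V$ in $L^p_{loc}$ for $p<2$. All the equations pass to the limit, and $\psi\in C(I;L^2)$ by Duhamel's formula.
\end{proof}

\begin{lema}\label{cont}
Let $u$ be a radial $H^\infty_y$ solution on a bounded interval $I$ with $S_I(\psi)<\infty$. Then $u$ extends beyond $I$.
\end{lema}

\begin{proof}
By \eqref{dV} we have $|\nabla V|\les|\psi||\nabla\Psi|$. With \eqref{nl} this gives
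\[
\|\nabla(V\Psi)\|_{L^{4/3}L^{4/3}}\les_{M}\|\psi\|_{L^4L^4}^2\|\nabla\Psi\|_{L^4L^4}.
\]
Divide $I$ into finitely many intervals on which $S$ is small. The Strichartz estimates show that $\nabla\Psi\in L^\infty L^2$. By \eqref{emb}, $\nabla u$ is bounded. The covariant energy inequalities \cite[(3.9)]{Di} and the Gagliardo--Nirenberg inequality then give $\frac d{dt}\|\nabla u\|_{H^s}^2\les_s\|\nabla u\|_{H^s}^2$ for the covariant Sobolev norms. Theorem \ref{local} applies.
\end{proof}

Define
\[
A_g(m)=\sup\{S_I(\psi):\ (e,\psi)\text{ a gauged solution for $g$ on a compact }I,\ M(\psi)\le m\},
\]
and let $m_0=m_0(g)$ be the supremum of those $m$ for which $A_g(m)<\infty$. By \eqref{small} we have $m_0>0$. Also by \eqref{small}, if $A_g(m)<\infty$ then there is $B_g(m)<\infty$ such that
\begin{equation}\label{lin}
S_I(\psi)\le B_g(m)M(\psi)\qquad\text{whenever }M(\psi)\le m .
\end{equation}
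Our goal is to show that $m_0=\infty$ for generic $g$.

\section{Concentration compactness}\label{cc}

A {\em critical element} is a gauged solution of mass $m_0<\infty$ on an open interval $I$, such that $S$ is infinite near both ends of $I$. Its time scale $\ell(t)>0$ is defined by
\[
S_{[t-\ell(t),t+\ell(t)]}(\psi)=1 .
\]
The function $\ell$ is $1$-Lipschitz, and $\ell(t)\le\dist(t,\partial I)$. The main result of this section is the following.

\begin{theo}\label{crit}
If $m_0<\infty$, then there is a critical element with $\ell(0)=2$ such that
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_{t\in I}\|\psi(t)\|_{L^2(r>R\sqrt{\ell(t)})}=0
\end{equation}
and
\begin{equation}\label{fin}
\sup_{t\in\R}\int_{I\cap[t,t+1]}\|r^{\frac12}\psi(s)\|_{L^\infty}ds<\infty .
\end{equation}
\end{theo}

To a sequence of parameters $(\lambda_n,t_n)$ we associate
\[
T_n\psi(t,r)=\lambda_n\psi(t_n+\lambda_n^2t,\lambda_nr).
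\]
Two sequences are {\em orthogonal} if
\[
\frac{\lambda_n}{\lambda_n'}+\frac{\lambda_n'}{\lambda_n}+\frac{|t_n-t_n'|}{\lambda_n^2}\to\infty,
\]
and {\em equivalent} if this quantity is bounded. Along a subsequence one of the two holds.

We use the linear profile decomposition \cite{MV,TVZ} in the following form. If $f_n$ is bounded in $L^2$ and $\eta>0$, then along a subsequence $e^{it\Delta_1}f_n$ is a finite sum of terms $T_n^{-1}\phi$, with fixed $\phi\in L^4L^4$, plus an error of $L^4L^4$ norm at most $\eta$. Translations and Galilean boosts do not occur for $e^{i\theta}f_n$, since a profile with such parameters would have infinitely many orthogonal rotated copies. See \cite[Theorem 7.3]{TVZ} and \cite[Section 4]{BIKT2}.

Instead of building approximate solutions, we decompose the solutions themselves.

\begin{prop}\label{prof}
Let $g_n\to g$, and let $(e_n,\psi_n)$ be gauged solutions for $g_n$ on compact intervals $I_n$, with bounded mass and bounded $S_{I_n}$. Extend $\psi_n$ by zero. Along a subsequence there are at most countably many pairwise orthogonal sequences $(\lambda^j_n,t^j_n)$, with $t^j_n\in I_n$, and nonzero gauged solutions $(e^j,\psi^j)$ for $g$, such that $T^j_n\psi_n\rightharpoonup\psi^j$ and
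\begin{equation}\label{dec}
\lim S_{I_n}(\psi_n)=\sum_jS(\psi^j),\qquad\sum_jM(\psi^j)\le\liminf M(\psi_n).
\end{equation}
Moreover, let $s_n\in I_n$ and let $z_n$ be the free wave equal to $\psi_n$ at time $s_n$. Then along a further subsequence $T_n^jz_n$ converges weakly to a free wave of mass $M(\psi^j)$.
\end{prop}

\begin{proof}
Let $F_n=V_n\psi_n$. Divide $I_n$ into $O(\epsilon^{-4/3})$ intervals on which the $L^{4/3}L^{4/3}$ norm of $F_n$ is at most $\epsilon$. On each of them $\psi_n$ is within $O(\epsilon)$ of a free wave in $L^4L^4$. The total error is $O(\epsilon^{2/3})$. Apply the linear decomposition to these free waves. Along a subsequence the rescaled characteristic functions of the intervals converge almost everywhere. Thus, for any $\eta>0$, the function $\psi_n$ is a finite sum of terms $T_n^{-1}\phi$ up to an error $\eta$.

Do this for a sequence $\eta\to0$ and pass to a diagonal subsequence. Choose one representative $T_n^j$ in each equivalence class of parameters that occurs. For each of our $\eta$ we then have a finite sum
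\[
\psi_n=\sum_j(T_n^j)^{-1}\phi^j+w_n,\qquad\limsup\|w_n\|_{L^4L^4}\le\eta .
\]
Let $\psi^j$ be the weak limit of $T^j_n\psi_n$, so that $T_n^jw_n\rightharpoonup\psi^j-\phi^j$. Orthogonality gives
\[
\sum_j\|\psi^j-\phi^j\|_{L^4L^4}^4\le\eta^4,\qquad
\Big\|\sum_j(T_n^j)^{-1}\phi^j\Big\|_{L^4L^4}^4\to\sum_j\|\phi^j\|_{L^4L^4}^4 .
\]
Letting $\eta\to0$ we obtain the first part of \eqref{dec}.

Discard the $j$ with $\psi^j=0$. For the others the rescaled intervals have a nondegenerate limit. So we may take $t_n^j\in I_n$, and Lemma \ref{weak} shows that $\psi^j$ belongs to a gauged solution.

For the last statement, rescale so that $T_n^j$ is the identity. If $s_n$ is bounded it follows from Lemma \ref{weak}. Suppose that $s_n\to-\infty$; the other case is symmetric. For a free wave $z$ and $T>0$, Duhamel's formula gives
\[
|\la\psi_n(-T),z(-T)\ra-\la z_n(0),z(0)\ra|\le\|F_n\|_{L^{4/3}L^{4/3}}\|z\|_{L^4((-\infty,-T];L^4)}.
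\]
Let $n\to\infty$ and then $T\to\infty$. We find that $z_n$ converges weakly to the free wave to which $\psi^j$ scatters, and this wave has mass $M(\psi^j)$. The second part of \eqref{dec} is now Bessel's inequality for $z_n$.
\end{proof}

\begin{prop}\label{PS}
Assume that $m_0<\infty$. Let $(e_n,\psi_n)$ be gauged solutions for $g$ on intervals containing $0$, with $\limsup M(\psi_n)\le m_0$. Assume that $S(\psi_n)\to\infty$ both on $\{t\ge0\}$ and on $\{t\le0\}$. After rescaling and passing to a subsequence, there is a critical element $(e,\psi)$ on an interval $I\ni0$ such that $\psi_n(0)\to\psi(0)$ in $L^2$, and $S_J(\psi_n)\to S_J(\psi)$ for every compact interval $J\subset I$.
\end{prop}

\begin{proof}
Let $0<\delta<m_0/2$ and $K>m_0B_g(m_0-\delta)$. Choose intervals $[a_n,0]$ and $[0,b_n]$ on each of which $S(\psi_n)=K$. By \eqref{lin} and \eqref{dec}, each of the two decompositions contains a profile of mass larger than $m_0-\delta$.

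Apply the last statement of Proposition \ref{prof} with $s_n=0$. By Bessel's inequality the parameters of these two profiles are not orthogonal. Their times lie on opposite sides of $0$, so both are equivalent to some $(\lambda_n,0)$. After rescaling, $\psi_n(0)$ has a weak limit of mass larger than $m_0-\delta$. Repeat this with $\delta\to0$. By Bessel's inequality again, the new scales are equivalent to the old ones. So the weak limit has mass $m_0$, and the convergence is strong.

It follows that on any intervals containing $0$ on which $S(\psi_n)$ is bounded there is at most one profile, the one with parameters $(1,0)$. For each integer $K$ take $[a_n,b_n]$ as above. We obtain a gauged solution on $[a^K,b^K]$ with $S=K$ on each side of $0$. These intervals increase strictly with $K$, so they are bounded. A diagonal argument gives the critical element on their union. The convergence of $S_J$ follows from \eqref{dec}.
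\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By the definition of $m_0$ and Proposition \ref{PS}, a critical element exists. Apply the same proposition to its translates by any times $t_n\in I$. Since the norms $S_J$ converge, so do the rescaled functions $\ell$. We may therefore take $\lambda_n=\sqrt{\ell(t_n)}$. Thus the orbit of every critical element, rescaled by $\sqrt{\ell(t)}$, is precompact in $L^2$. This gives \eqref{tight}.

Next we arrange that
\begin{equation}\label{lower}
\ell(t)\ge c\min(1,\dist(t,\partial I))
\end{equation}
for some $c>0$. We use the doubling argument of \cite{PQS}. If \eqref{lower} fails, then for each $n$ there is $t$ with $\dist(t,\partial I)>4n\ell(t)$. As long as there is $t'$ with $|t'-t|\le n\ell(t)$ and $\ell(t')<\ell(t)/2$, replace $t$ by $t'$. The points stay in a compact subset of $I$, so the process stops at some $t_n$. Rescaling at these times yields a critical element with $I=\R$ and $\ell\ge\frac12$.

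By \eqref{str}, the integral of $\|r^{1/2}\psi\|_{L^\infty}$ over $[t-\ell(t),t+\ell(t)]$ is $O(\ell(t)^{3/4})$. The integral in \eqref{fin} is therefore bounded by a multiple of $1+\int_{I\cap[t,t+1]}\ell^{-1/4}$, and \eqref{fin} follows from \eqref{lower}. A translation and a scaling give $\ell(0)=2$.
\end{proof}

\section{Regularity of the critical element}\label{reg}

The result of this section holds for every K\"ahler metric.

\begin{theo}\label{tame}
There are constants $C(j,m,A)$, continuous and increasing in $A$, with the following property. Let $u$ be the map associated to a critical element as in Theorem \ref{crit}, with mass at most $m$. Then $u$ solves \eqref{SM} on $(-1,1)\times\R^2$, and there
\begin{equation}\label{tb}
|\partial_t^ju|+|\partial_t^j\nabla u|\le C(j,m,[g]_{j+10})\,\la r\ra^{-2j},\qquad j\ge0 .
\end{equation}
\end{theo}

In this section the implicit constants in estimates involving $j$ time derivatives depend only on $j$, $m$ and $[g]_{j+10}$. They do not depend on the rate in \eqref{tight} or on the size of \eqref{fin}.

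\subsection{Estimates away from the origin}
Set $v=r^{1/2}\psi$ for $t\in I$, and $v=0$ for $t\notin I$. In this subsection Lebesgue spaces refer to $dr$. At a finite end of $I$ we have $\ell\to0$, so by \eqref{tight} $v$ tends to zero in $L^2(r>\rho)$ for every $\rho>0$. Hence on all of $\R\times(0,\infty)$,
\begin{equation}\label{veq}
(i\partial_t+\partial_r^2)v=f,\qquad f=\Big(V+\frac3{4r^2}\Big)v .
\end{equation}
Since $\ell(t)\le2+|t|$, we also have
\begin{equation}\label{norad}
\lim_{|t|\to\infty}\|v(t)\|_{L^2(r>c|t|)}=0\qquad\text{for all }c>0 .
\end{equation}
Both \eqref{veq} and \eqref{norad} are preserved by scaling.

Let $\chi$ be smooth, with $\chi=0$ for $r\le\frac14$ and $\chi=1$ for $r\ge\frac12$. We regard $w=\chi v$ as a function on the real line. It solves
\[
(i\partial_t+\partial_r^2)w=\chi f+h,\qquad h=2\partial_r(\chi'v)-\chi''v .
\]
For dyadic $K\ge1$ let $P_K^\pm$ be the Littlewood--Paley projections to $\pm\xi\in[K/2,2K]$. For $s>0$ the kernel $G(s,r-r')$ of $e^{-is\partial_r^2}P_K^+$ has phase $\xi(r-r')+s\xi^2$. By stationary phase $|G|\les s^{-1/2}$. Integration by parts gives, for all $L$,
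\begin{equation}\label{ker}
|\partial_s^a\partial_r^bG|\les K^{1+2a+b}(1+K|r-r'|+K^2s)^{-L}\qquad\text{if }r'-r\le Ks/2 .
\end{equation}
By \eqref{norad} and \eqref{ker}, $e^{-is\partial_r^2}P_K^+w(t+s)\to0$ pointwise as $s\to\infty$. Therefore
\begin{equation}\label{rep}
P_K^+w(t,r)=i\int_0^\infty\!\!\int G(s,r-r')(\chi f+h)(t+s,r')\,dr'ds .
\end{equation}
There is a symmetric formula for $P_K^-w$ which uses the past.

We evaluate \eqref{rep} for $r\ge1$. The function $h$ is supported in $[\frac14,\frac12]$ and is bounded in $H^{-1}$. By \eqref{ker} its contribution is $O(K^{-\infty})$, together with all derivatives in $t$ and $r$; the time derivatives are moved onto the kernel. For any function $F$ and $r\ge1$ we have
\begin{equation}\label{ker2}
\int|G(s,r-r')||F(r')|dr'\les s^{-\frac12}\|F\|_{L^1(r'\ge1+Ks/2)}+K(1+K^2s)^{-2}\|F\|_{L^1}.
\end{equation}

\begin{lema}\label{point}
We have $|v|\les r^{-1/2}$, that is $|\psi|\les r^{-1}$.
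\end{lema}

\begin{proof}
Let $\beta(t,R)=\|v(t)\|_{L^\infty(r\ge R)}$. By \eqref{V} and the mass bound,
\[
|V|\les r^{-1}|v|^2+r^{-2}+r^{-\frac32}\beta(t,r).
\]
Using the mass bound once more,
\[
\|f(t)\|_{L^1(r\ge R)}\les R^{-1}\beta(t,R)+R^{-\frac32}.
\]
This estimate is linear in $\beta$. Together with \eqref{rep} and \eqref{ker2} it gives, for $r\ge1$,
\[
|P_K^\pm w(t,r)|\les\int_0^\infty k_K(s)\big(1+\beta(t\pm s,\tfrac14)\big)ds,
\]
where
\[
k_K(s)=\frac{s^{-1/2}}{1+Ks}+\frac K{(1+K^2s)^2},\qquad\int_0^\infty k_Kds\les K^{-\frac12}.
\]
By Bernstein's inequality the frequencies below $K_0$ contribute $O(K_0^{1/2})$ to $w$.

For $\epsilon>0$ let
\[
B_\epsilon(R)=\sup_t\frac1\epsilon\int_t^{t+\epsilon}\beta(s,R)ds .
\]
Summing over $K\ge K_0$ we get $B_\epsilon(1)\le CK_0^{1/2}+CK_0^{-1/2}B_\epsilon(\frac14)$, with $C$ independent of $\epsilon$. Fix $K_0$ large and rescale. For all $R>0$ we obtain
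\[
R^{\frac12}B_\epsilon(R)\le C'+\frac12\Big(\frac R4\Big)^{\frac12}B_\epsilon\Big(\frac R4\Big).
\]
By \eqref{fin}, $B_\epsilon$ is a bounded function of $R$. Iterating the inequality gives $R^{1/2}B_\epsilon(R)\le2C'$. Now let $\epsilon\to0$.
\end{proof}

By \eqref{frame} and this lemma, $\partial_re=O(r^{-1})$ and $\partial_te$ is bounded in $H^{-1}_{loc}$. So $e$ has a limit at each finite end of $I$, and the limit is constant in $r$. We extend $e$ by this constant. Then \eqref{frame} holds for all $t\in\R$.

\begin{lema}\label{ext}
For $j\ge0$ and $0\le l\le2$ we have on $\R\times(0,\infty)$
\[
|\partial_t^j\partial_r^l\psi|\les r^{-1-2j-l},\qquad|\partial_t^je|\les r^{-2j},\qquad|\partial_t^jV|\les r^{-2-2j}.
\]
\end{lema}

\begin{proof}
Write $\phi\in C^\sigma_\gamma$ if the function $r\mapsto\rho^\gamma\phi(t,\rho r)$ is bounded in the H\"older space $C^\sigma([1,2])$, uniformly in $t\in\R$ and $\rho>0$. We show by induction on $j$ that
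\begin{equation}\label{ind}
\partial_t^jv\in C^{9/4}_{2j+1/2}.
\end{equation}
Assume this for all orders below $j$, and let $\sigma\in\{0,\frac14,\frac34,\frac54,\frac74\}$. We claim that
\begin{equation}\label{gain}
\partial_t^jv\in C^\sigma_{2j+1/2}\ \Longrightarrow\ \partial_t^jf\in C^\sigma_{2j+5/2}\ \Longrightarrow\ \partial_t^jv\in C^{\sigma+1/2}_{2j+1/2}.
\end{equation}

For the first implication, the second equation in \eqref{frame} expresses $\partial_t^ie$ through at most $i-1$ time derivatives of $e$, $V$, $\psi$ and $\partial_r\psi$. Together with \eqref{V} this gives $|\partial_t^ie|\les r^{-2i}$ for $i\le j$, by induction on $i$. The first equation in \eqref{frame}, differentiated $i$ times in $t$, improves this to $\partial_t^ie\in C^\sigma_{2i}$. Then \eqref{V} gives $\partial_t^iV\in C^\sigma_{2i+2}$ for $i\le j$, and the bound on $\partial_t^jf$ follows. Here $\cR'$ is differentiated at most $j+2$ times, so at most $j+5$ derivatives of $g$ occur.

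For the second implication it suffices by scaling to estimate $\partial_t^jw$ on $[1,2]$. The part of $\chi\partial_t^jf$ at frequency $K$ is $O(K^{-\sigma}\la r\ra^{-5/2})$. Differentiate \eqref{rep} $j$ times in $t$ and use \eqref{ker2}. For $r\ge1$ this gives
\[
|\partial_r^bP_K^\pm\partial_t^jw|\les K^{b-\sigma-\frac12}.
\]
The frequencies below $1$ are bounded by the hypothesis on $\partial_t^jv$. This proves \eqref{gain}.

For $j=0$ we start from Lemma \ref{point}, with $\sigma=0$. For $j\ge1$ we start from $\sigma=\frac14$, which is provided by
\[
\partial_t^jv=i\partial_r^2\partial_t^{j-1}v-i\partial_t^{j-1}f .
\]
At most five applications of \eqref{gain} give \eqref{ind}. The bounds for $e$ and $V$ were obtained along the way.
\end{proof}

\subsection{Estimates near the origin}
We now use $S_{[-2,2]}(\psi)=1$. We need one linear fact. Let $w\in L^2(\R\times\R^2)$ be supported in $|t|,|x|\le2$, and let $F=(i\partial_t+\Delta)w$. Then
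\begin{equation}\label{poh}
\|\nabla w\|_{L^2}\les\|F\|_{L^2}+\|w\|_{L^2},\qquad\|\nabla w\|_{L^2}\les\|rF\|_{L^2}+\|w/r\|_{L^2}.
\end{equation}
Indeed, $x\cdot\nabla+1$ is antisymmetric and commutes with $\partial_t$. Hence
\[
\|\nabla w\|_{L^2}^2=-\Re\la F,x\cdot\nabla w+w\ra ,
\]
and \eqref{poh} follows. To justify the identity, mollify $w$ in time. Then $\Delta w\in L^2$ in the first case. In the second case $r\Delta w\in L^2$, and elliptic estimates on dyadic annuli give $\nabla w,\ r\nabla^2w\in L^2$. This allows the integration by parts.

Below, \eqref{poh} is applied after multiplying by a cutoff in $t$, and by a cutoff in $x$ which equals $1$ for $r\le1$. The commutators with the spatial cutoff are bounded by Lemma \ref{ext}. The time interval shrinks at each step but always contains $[-1,1]$.

\begin{lema}\label{int}
For every $j\ge0$ we have $\|\partial_t^j\Psi\|_{L^\infty([-1,1];H^1(r\le2))}\les1$.
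\end{lema}

\begin{proof}
Let $j=0$. By \eqref{str} we have $\Psi/r\in L^2L^2$, and $|V|\les r^{-2}$ by Lemma \ref{ext}. The second bound in \eqref{poh} and Lemma \ref{ext} give $\nabla\Psi\in L^2L^2$. By \eqref{dV}, \eqref{V} and \eqref{emb},
\[
\|V(t)\|_{L^\infty}+\|\nabla V(t)\|_{L^2}\les\|\nabla\Psi(t)\|_{L^2}^2 .
\]
The right side is integrable in time. By \eqref{emb}, the left side controls the norm of multiplication by $V(t)$, both on $L^2$ and on the functions $e^{i\theta}\phi(r)$ in $H^1$. So the linear equation $(i\partial_t+\Delta)\Psi=V\Psi$ is well-posed in both spaces. There is a time at which $\|\Psi\|_{H^1}\les1$, and the claim for $j=0$ follows.

Assume the claim for all orders up to $j$, and let $D=\{r\le2\}$. By \eqref{emb} the functions $\partial_t^i\psi$ are bounded for $i\le j$. Integrating the first equation in \eqref{frame} inward from $r=2$, we find that $\partial_t^ie$ is bounded for $i\le j$, and that
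\[
|\partial_t^{j+1}e(t,r)|\les1+\int_r^2|\partial_t^{j+1}\psi(t,s)|ds .
\]
By \eqref{dV}, $\partial_t^iV$ is bounded in $L^\infty(D)\cap H^1(D)$ for $i\le j$. Hence $\partial_t^j(V\Psi)\in L^\infty H^1(D)$. Moreover
\begin{equation}\label{top}
\|\partial_t^{j+1}(V\Psi)\|_{L^2H^s(D)}\les1+\|\partial_t^{j+1}\Psi\|_{L^2H^s(D)},\qquad s=0,1 .
\end{equation}
To see this, note that in each term at most one factor carries $j+1$ time derivatives. For $s=0$ use \eqref{V} and \eqref{hardy}. For $s=1$ use \eqref{dV} and \eqref{emb}. The same bounds hold for difference quotients in time, which justifies the differentiation.

Apply the first bound in \eqref{poh} to $\nabla\partial_t^j\Psi$. We get $\nabla^2\partial_t^j\Psi\in L^2L^2(D)$, so by the equation $\partial_t^{j+1}\Psi\in L^2L^2(D)$. By \eqref{top} with $s=0$, we may apply \eqref{poh} to $\partial_t^{j+1}\Psi$. This gives $\partial_t^{j+1}\Psi\in L^2H^1(D)$. By \eqref{top} with $s=1$, the cutoff of $\partial_t^{j+1}\Psi$ solves a Schr\"odinger equation with source in $L^1H^1$. The energy estimate completes the induction.
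\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
The map $u$ is the base point of $e$, and $u_r=e\psi$. So \eqref{tb} follows from Lemma \ref{ext} for $r\ge1$, and from Lemma \ref{int} and its proof for $r\le1$. By \eqref{frame}, $u$ solves \eqref{SM} for $r>0$. As $u$ is Lipschitz, the equation holds across $r=0$.
\end{proof}

\section{Rigidity for generic metrics}\label{rig}

Fix the constants in Theorem \ref{tame} and a number $m$. A radial solution of \eqref{SM} on $(-1,1)\times\R^2$ is called {\em tame} if it satisfies \eqref{tb} for all $j$. The equation expresses $\Delta u$ through $u$, $u_t$ and $\nabla u$. So a tame solution is smooth, and $\partial_t^j\Delta u$ obeys \eqref{tb} with a constant depending on $[g]_{j+11}$. In particular, if $g_n\to g$ in $\cK$, then tame solutions for $g_n$ have a subsequence which converges in $C^1_{loc}$ to a tame solution for $g$.

\begin{theo}\label{gen}
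The set of $g\in\cK$ which admit a nonconstant tame solution is meagre.
\end{theo}

\subsection{The perturbation}
Let $u_*$ be a nonconstant tame solution for a metric $g_*$. Then $(t,r)\mapsto u_*(t,r)$ has rank two at some point. Indeed, suppose that $u_t$ and $u_r$ are linearly dependent everywhere. Then
\[
\frac1{2r^2}\partial_r(r^2|u_r|^2)=g(\tau(u),u_r)=-g(Ju_t,u_r)=0 .
\]
So $u_r=0$, and by \eqref{SM} the solution is constant.

Take holomorphic coordinates $z_1,\dots,z_d$ near the image of a point of rank two. After a linear change of coordinates, $z_1\circ u_*$ has rank two at this point. Let $\chi\in C_c^\infty$ be supported in the chart and equal to $1$ near the image point.

Given $c\in\C$ and a radial $C^1$ map $u$, a {\em crossing} is a point $(t,r)$ where $u\in\supp\chi$ and $z_1(u)=c$. It is {\em regular} if $(t,r)\mapsto z_1(u)\in\R^2$ has invertible differential there. At a regular crossing $r>0$, and $dt=\eta\cdot d(z_1(u))$ for a unique nonzero $\eta\in\R^2$.

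We make the following choices, in order.
\begin{itemize}
\item By Sard's theorem, choose $c$ so that all crossings of $u_*$ are regular, and so that at one of them, $(t_*,r_*)$, the value of $u_*$ is interior to $\{\chi=1\}$.
\item Choose $\kappa_0>0$ with $2\kappa_0|\eta|<1$ at $(t_*,r_*)$.
\item Choose $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $t_*$.
\item Let $\cV=\{g\in\cK:[g]_{11}<[g_*]_{11}+1\}$. By \eqref{tb} there is $R>r_*$ such that every tame solution $u$ for a metric in $\cV$ satisfies
\begin{equation}\label{slow}
|\partial_tz_1(u)|\le\kappa_0/4\qquad\text{where $r\ge R$ and $u$ is near }\supp\chi .
\end{equation}
\end{itemize}
Let $\cU$ be the set of radial $C^1$ maps with the following two properties. All crossings in $\supp\zeta\times[0,R+1]$ are regular. At one of them $r<R$, $2\kappa_0|\eta|<1$, and $(t,u)$ is interior to $\{\zeta=1\}\times\{\chi=1\}$. This set is open in $C^1_{loc}$ and contains $u_*$. Fix a closed neighborhood $\cC\subset\cU$ of $u_*$.

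Let $\varphi$ be a real radial Schwartz function on $\C$ whose Fourier transform is positive on the open unit disc and zero outside it. For $g\in\cV$, an integer $k\ge200$ and large $\mu$, define a metric $g_\mu\in\cK$ by
\begin{equation}\label{pert}
(g_\mu)_{a\bar b}=g_{a\bar b}+\partial_a\partial_{\bar b}\Big(\mu^{-k}\chi(z)\varphi\big(\mu(z_1-c)\big)\Big).
\end{equation}
As $\mu\to\infty$ the norm $[g_\mu]_{k-2}$ stays bounded, and $g_\mu\to g$ in $C^{k-3}$.

\begin{prop}\label{key}
If $\mu$ is large, then $g_\mu$ has no tame solution in $\cC$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{gen}]
The set $\mathcal B$ of $g\in\cV$ which have a tame solution in $\cC$ is closed in $\cV$, by the compactness noted above. Every $C^\infty$ neighborhood of $g\in\cV$ contains a $C^{k-3}$ neighborhood for some $k\ge200$. By Proposition \ref{key}, $\mathcal B$ has empty interior.

The set of pairs $(g_*,u_*)$, with $u_*$ a nonconstant tame solution for $g_*$, is a subset of a separable metrizable space. So countably many of the sets $\cV\times\operatorname{int}\cC$ cover it. The metrics in the theorem thus lie in a countable union of nowhere dense sets.
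\end{proof}

The rest of this section proves Proposition \ref{key}. Suppose that $u=u_\mu\in\cC$ is a tame solution for $g_\mu$, along a sequence $\mu\to\infty$. From now on constants may depend on $g$ and $k$, but not on $\mu$. All geometric quantities refer to the fixed smooth metric $g$. Put
\[
l_0=k-13,\qquad\Lambda=\mu^{9/10},\qquad\rho=\mu^{1/10}.
\]
Since $[g_\mu]_{k-2}$ is bounded, we have
\begin{equation}\label{unif}
|\partial_t^ju|+|\partial_t^j\nabla u|+|\partial_t^j\Delta u|\les\la r\ra^{-2j},\qquad j\le l_0 .
\end{equation}
Along a subsequence $u$ converges in $C^1_{loc}$ to some $u_\infty\in\cC$.

\subsection{The linearized equation}
Let $\cE(u)=\tau(u)+Ju_t$. The equation for $g_\mu$ reads
\[
\cE(u)+(\Gamma_\mu-\Gamma)(u_r,u_r)=0,
\]
where $\Gamma_\mu$ and $\Gamma$ are the Christoffel symbols of $g_\mu$ and $g$. For K\"ahler metrics,
\[
(\Gamma_\mu-\Gamma)^a_{bc}=(g_\mu)^{a\bar e}\nabla_b(g_\mu-g)_{c\bar e}.
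\]
Hence $\cE(u)+\cD(u)=O(\mu^{5-2k})$, where
\begin{equation}\label{D}
\cD(u)=\sum_{|\alpha|\le3}\mu^{|\alpha|-k}(\partial^\alpha\varphi)\big(\mu(z_1(u)-c)\big)\,B_\alpha(u)(u_r,u_r).
\end{equation}
The tensors $B_\alpha$ are smooth, independent of $\mu$, and supported in $\supp\chi$. The terms with $|\alpha|=3$ add up to
\begin{equation}\label{lead}
\mu^{3-k}\chi(u)\,(\partial^2\bar\partial\varphi)\big(\mu(z_1(u)-c)\big)\,\big(\partial_rz_1(u)\big)^2X(u),
\end{equation}
where $X^a=g^{a\bar1}$ does not vanish.

We linearize around a map which has no time frequencies near $\mu$. Mollify $u$ in time at scale $\Lambda^{-1}$, using a compactly supported kernel of integral one whose moments of order $1,\dots,l_0$ vanish. Project the result to $N$ and call it $\tilde u$. We work for $t$ near $\supp\zeta$.

Write $\phi\in\cO(l)$ if $|\partial_t^j\phi|\les_j1+\Lambda^{j-l}$ for all $j\ge0$. For $l\ge0$ this class is closed under products and smooth compositions, and $\partial_t$ maps $\cO(l)$ to $\cO(l-1)$. By \eqref{unif},
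\[
\tilde u,\ \nabla\tilde u,\ \Delta\tilde u\in\cO(l_0),\qquad\la r\ra^2\tilde u_t\in\cO(l_0-1).
\]
Let $\tilde e$ be a unitary frame along $\tilde u$ which is parallel in $r$, and parallel in $t$ at $r=0$. Write $\nabla_t\tilde e=\tilde eA$. Then
\[
\partial_rA=\tilde e^{-1}R(\tilde u_r,\tilde u_t)\tilde e,\qquad A(t,0)=0 .
\]
The factor $\tilde u_t$ and its time derivatives are integrable in $r$. Induction on the number of time derivatives therefore gives $\tilde e,A\in\cO(l_0-1)$.

Define a $\C^d$ valued function $\xi$ by $u=\exp_{\tilde u}(\tilde e\xi)$. By \eqref{unif},
\begin{equation}\label{xi}
|\xi|+|\nabla\xi|\les\Lambda^{-l_0}\la r\ra^{-2l_0},\qquad|\xi_t|+|\Delta\xi|\les\Lambda^{1-l_0}.
\end{equation}
Transport the equation from $u$ to $\tilde u$ along the geodesic which joins them, and expand in $\xi$. We obtain
\begin{equation}\label{lineq}
\tilde e^{-1}\cE(\tilde u)+\mathcal L\xi+\tilde e^{-1}\cD(\tilde u)=O(\mu^{-\frac32k}),\qquad\mathcal L=i\partial_t+\Delta+W,
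\end{equation}
where
\[
W\xi=iA\xi+\tilde e^{-1}R(\tilde e\xi,\tilde u_r)\tilde u_r .
\]
The right side of \eqref{lineq} collects three errors. The quadratic terms in $\xi$ are $O(\Lambda^{2-2l_0})$. The change from $\cD(u)$ to $\cD(\tilde u)$ is $O(\mu^{4-k}\Lambda^{-l_0})$. The last is the error $O(\mu^{5-2k})$ above.

The operator $W$ is real linear, say $W\xi=W_1\xi+W_2\bar\xi$, with $W_1,W_2\in\cO(l_0-1)$. It is symmetric for the real inner product, so $\mathcal L$ is formally symmetric.

\subsection{A test wave}
Let $\omega=\kappa\mu$ with $\kappa\in[\kappa_0,2\kappa_0]$, and let $a_*\in\C^d$ be a unit vector. All estimates below are uniform in $\kappa$. On $r\le2\rho$ we construct an approximate solution of $\mathcal L\Phi=0$ of the form
\[
\Phi=\sum_{l=0}^{l_0-2}\big(e^{-i\omega t}a_l+e^{i\omega t}b_l\big).
\]
We start from $a_0=\zeta(t)J_0(\sqrt\omega\,r)a_*$ and $b_0=0$. Then we solve
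\begin{align*}
(\Delta+\omega)a_{l+1}&=-(i\partial_ta_l+W_1a_l+W_2\bar b_l),\\
(\Delta-\omega)b_{l+1}&=-(i\partial_tb_l+W_1b_l+W_2\bar a_l).
\end{align*}
The first equation is solved by variation of parameters from $r=0$. The second is solved with the decaying fundamental solution, after truncating the source to $r\le2\rho$.

Consider the norm $\sup_{r\le2\rho}(\sqrt\omega\,r)^{1/2}|\phi(r)|$. Since $|J_0(x)|+|Y_0(x)|\les x^{-1/2}$, the first solution operator has norm
\[
\les\int_0^{2\rho}\frac{r\,dr}{\sqrt\omega\,r}\les\mu^{-\frac25}.
\]
The second has norm $O(\mu^{-1})$. Both commute with $\partial_t$. By induction,
\begin{equation}\label{amp}
\mu^{\frac25l}(\sqrt\omega\,r)^{\frac12}(a_l,b_l)\in\cO(l_0-l).
\end{equation}
All the amplitudes are supported in $t\in\supp\zeta$. The sum telescopes, and
\begin{equation}\label{res}
|\mathcal L\Phi|\les\mu^{-\frac25(l_0-2)}(\sqrt\omega\,r)^{-\frac12}.
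\end{equation}

\subsection{The emitted wave}
Let $\chi_\rho$ be a radial cutoff equal to $1$ for $r\le\rho$ and supported in $r\le2\rho$. We estimate in two ways the quantity
\[
\mathcal I=\Re\iint\la\tilde e^{-1}\cD(\tilde u),\chi_\rho\Phi\ra\,rdrdt .
\]

First we use \eqref{lineq}. The function $\tilde e^{-1}\cE(\tilde u)$ belongs to $\cO(0)$. Each integration by parts in $t$ against $e^{\pm i\omega t}$ gains $\Lambda/\mu$, so this term contributes $O(\mu^{-\infty})$. For the term $\mathcal L\xi$ we write
\[
\Re\iint\la\mathcal L\xi,\chi_\rho\Phi\ra=\Re\iint\la\chi_\rho\xi,\mathcal L\Phi\ra-\Re\iint\la[\Delta,\chi_\rho]\xi,\Phi\ra .
\]
By \eqref{xi} and \eqref{res} the first integral is $O(\rho^2\Lambda^{-l_0}\mu^{-\frac25(l_0-2)})$. The second is supported in $r\ge\rho$, where the decay in \eqref{xi} applies. It is $O(\rho^2\Lambda^{-l_0}\rho^{-2l_0})$. Since $\Lambda\rho^2=\mu^{11/10}$ and $k\ge200$, we conclude that
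\begin{equation}\label{upper}
|\mathcal I|\les\mu^{-\frac{11}{10}k+15}=o(\mu^{\frac34-k}).
\end{equation}

Next we compute $\mathcal I$ from \eqref{D}. Split the integral with a cutoff in $r$ which equals $1$ for $r\le R$ and vanishes for $r\ge R+1$.

In the outer part, write $\partial^\alpha\varphi$ as a Fourier integral over $|\sigma|\le1$. The phases are
\[
\mu\,\sigma\cdot(z_1(\tilde u)-c)\pm\omega t .
\]
By \eqref{slow} and \eqref{unif}, their first time derivatives have modulus at least $\omega/2$. Their derivatives of order $j\ge2$ are $O(\mu\Lambda^{j-1})$. Each time derivative of the amplitudes costs at most $\Lambda$. Repeated integration by parts in $t$ shows that the outer part is $O(\mu^{-\infty})$.

For the inner part, recall that $\tilde u\to u_\infty\in\cU$ in $C^1_{loc}$. The map $u_\infty$ has finitely many crossings in $\supp\zeta\times[0,R+1]$, and they are regular. Near each of them the equation $z_1(\tilde u)=c$ has exactly one solution $(t_\nu,r_\nu)$. These points converge, as $\mu\to\infty$, to distinct points with $r>0$. Outside small fixed neighborhoods of them the integrand is $O(\mu^{-\infty})$, because $\varphi$ is a Schwartz function.

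Near $(t_\nu,r_\nu)$ we use $Z=\mu(z_1(\tilde u)-c)$ as the variable of integration. This produces a factor $\mu^{-2}$. Let $\eta_\nu$ be the vector $\eta$ of the limiting crossing. For bounded $Z$,
\begin{align*}
\omega t&=\omega t_\nu+\kappa\,\eta_\nu\cdot Z+o(1),\\
J_0(\sqrt\omega\,r)&=\Big(\frac2{\pi\sqrt\omega\,r_\nu}\Big)^{\frac12}\Big(\cos\big(\sqrt\omega\,r_\nu-\tfrac\pi4\big)+o(1)\Big).
\end{align*}
By \eqref{D} and \eqref{amp}, only \eqref{lead} and $a_0$ contribute at leading order. Pass to a subsequence along which the frames $\tilde e(t_\nu,r_\nu)$ converge. Dominated convergence gives
\begin{equation}\label{main}
\mathcal I=\mu^{\frac34-k}\Big(\Re\sum_\nu d_\nu(\kappa)e^{i\omega t_\nu}\cos\big(\sqrt\omega\,r_\nu-\tfrac\pi4\big)+o(1)\Big).
\end{equation}
The functions $d_\nu$ are smooth and independent of $\mu$. Each is a constant multiple of
\[
\kappa^{-\frac14}\int_\C(\partial^2\bar\partial\varphi)(Z)\,e^{i\kappa\eta_\nu\cdot Z}dZ .
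\]
The modulus of this integral is a positive multiple of $|\kappa\eta_\nu|^3\hat\varphi(\kappa\eta_\nu)$.

Consider the crossing singled out in the definition of $\cU$. There all the cutoffs equal $1$, the derivative $\partial_rz_1(u_\infty)$ is not zero, and $\hat\varphi(\kappa\eta_\nu)>0$. Choose $a_*$ parallel to the limit of $\tilde e^{-1}X$ at this crossing. Then the corresponding $d_\nu$ does not vanish on $[\kappa_0,2\kappa_0]$.

Compare \eqref{main} with \eqref{upper}, both for $a_*$ and for $ia_*$. We obtain, uniformly in $\kappa$,
\[
\sum_\nu d_\nu(\kappa)e^{i\kappa\mu t_\nu}\cos\big(\sqrt{\kappa\mu}\,r_\nu-\tfrac\pi4\big)\to0 .
\]
Expand the cosines, take the square of the modulus and integrate in $\kappa$. The cross terms have phases $\kappa\mu\,\delta t+\sqrt{\kappa\mu}\,\delta r$. Here $(\delta t,\delta r)$ is the difference of two of the points $(t_\nu,\pm r_\nu)$, so it converges to a nonzero limit. If the limit of $\delta t$ is not zero, the first derivative of the phase has size $\mu$. Otherwise the second derivative has size $\sqrt\mu$. By van der Corput's lemma the cross terms tend to zero. Hence
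\[
\sum_\nu\int_{\kappa_0}^{2\kappa_0}|d_\nu(\kappa)|^2d\kappa=0 .
\]
This is a contradiction, and Proposition \ref{key} is proved.

\section{Proof of the main result}

Let $m=E/\pi$ and
\[
\cK_E=\{g\in\cK:A_g(m)<\infty\}.
\]

We first show that $\cK_E$ is dense. If $g\notin\cK_E$, then $m_0(g)\le m$. By Theorems \ref{crit} and \ref{tame}, $g$ admits a tame solution. This solution is not constant, because its mass is $m_0>0$. By Theorem \ref{gen} the complement of $\cK_E$ is meagre, so $\cK_E$ is dense.

Next we show that $\cK_E$ is open. Suppose that $g\in\cK_E$, and that $g_n\to g$ with $g_n\notin\cK_E$. Then there are gauged solutions for $g_n$ with mass at most $m$ and $S=mB_g(m)+1$. Their profiles in Proposition \ref{prof} are gauged solutions for $g$ with total mass at most $m$. This contradicts \eqref{lin} and \eqref{dec}.

Now fix $g\in\cK_E$ and let $u_0$ be as in part i). The solution given by Theorem \ref{local} is radial, by uniqueness. By Section \ref{gauge} it defines a gauged solution, so $S_I(\psi)\le A_g(m)$ on every compact interval $I$ of existence. By Lemma \ref{cont} the solution is global. Since $|\nabla u|=|\psi|$, we have \eqref{L4}, and scattering follows from \eqref{str} and \eqref{nl}.

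For part ii), choose a parallel unitary frame $e_0$ along $u_0$ and write $\partial_ru_0=e_0\phi$. Approximate $\phi$ in $L^2$ by functions $\phi_n\in C_c^\infty(0,\infty)$ of mass at most $m$. Solve $\partial_re=H_e(\phi_n)$ with $e(1)=e_0(1)$. The base points of these frames are smooth radial maps which are constant near infinity, and the frames converge locally uniformly to $e_0$. Apply part i) to these maps, and then Lemma \ref{weak} on the intervals $[-n,n]$. The limit is a global gauged solution with data $(e_0,\phi)$ and $S_\R(\psi)\le A_g(m)$, so it scatters.

The last assertion of Theorem \ref{MT} holds on the intersection of the sets $\cK_E$ over the positive integers $E$. \qed

\end{document}
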